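# Wigner–Dyson statistics and delocalization for the Anderson Hamiltonian with two-dimensional white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson Hamiltonian with white noise on the two-dimensional torus of side $L$, at energies $(\log L)^A\le E\le L^2(\log L)^{-A}$. We prove that the local eigenvalue statistics converge to those of the Gaussian orthogonal ensemble and that the eigenfunctions extend over the whole torus. In this sense the localization length at energy $E$ is at least $\exp(E^{1/A})$. We also prove Berry's random wave conjecture for this operator when $E$ exceeds every power of $\log L$.

## 1 Introduction

**Background.** The *Anderson Hamiltonian* with white noise is the operator $-\Delta+\xi$, where $\xi$ is a centered Gaussian field with covariance $\delta(x-y)$. In two dimensions its definition requires a renormalization. Allez and Chouk [3] carried this out on the torus, Chouk and van Zuijlen [7] on boxes, and Hsu and Labbé [15] on the plane. Mouzard [18] proved the Weyl law on a fixed surface. Matsuda [17] showed that the eigenvalue counting measures on growing boxes converge to an integrated density of states, and determined its Lifshitz tail.

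The density of states does not tell us whether eigenfunctions are localized or whether neighbouring eigenvalues repel. In one dimension these questions were answered by Dumaz and Labbé [10, 11]. On an interval of length $L$, the eigenfunctions are localized and the eigenvalues have Poisson statistics for $1\ll E\ll L$, and delocalization sets in at $E\asymp L$.

A different picture is predicted in two dimensions. The mean free path at energy $E$ has order $\sqrt E$, but the scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan [2] gives a localization length $\exp(cE)$. Between these lengths, that is, for $\log L\ll E\ll L^2$, the system should behave as a metal. Its eigenvalues should follow the *Gaussian orthogonal ensemble* (GOE), see Efetov [12], and its eigenfunctions should resemble the random waves of Berry [5].

The rigorous results known to us in two dimensions stay much closer to the mean free path. For a regular potential with small coupling $\gamma$, which corresponds to $\gamma=E^{-1/2}$, the mean free path is $\gamma^{-2}$ wavelengths. Schlag, Shubin and Wolff [21] showed that most eigenfunctions have localization length at least $\gamma^{-2+\epsilon}$. Diffusion up to times $\gamma^{-2-c}$, for a fixed small $c$, was proved by Erdős, Salmhofer and Yau [13] in dimension at least three. Hernández [14] and Black, Drogin and Hernández [6] reached such times in dimension two as well. Two recent preprints announce, for lattice models, pure point spectrum in dimension two [19] and absolutely continuous spectrum at weak disorder in higher dimensions [20].

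**Main result.** We establish the metallic picture in the whole predicted range, up to powers of $\log L$ at its two ends. Let $\mathcal H_L$ be the Anderson Hamiltonian on $\mathbb T_L=(\mathbb R/L\mathbb Z)^2$. Let $\lambda_{i,L}$ be its eigenvalues and $N_L=L^{-2}\sum_i\delta_{\lambda_{i,L}}$. We write $\mathrm{Sine}_1$ for the bulk limit of the GOE eigenvalues, normalized to have intensity one.

**Theorem 1.1.** *There is an absolute constant $A$ such that the following holds as $L\to\infty$, for every $E=E(L)$ with*
$$(\log L)^A\le E\le L^2(\log L)^{-A}.\tag{1.1}$$

*(i) The point process $\{\frac{L^2}{4\pi}(\lambda_{i,L}-E)\}_i$ converges in law to $\mathrm{Sine}_1$.*

*(ii) The following two statements hold outside an event whose probability decays faster than every power of $L$. Every normalized eigenfunction $\psi$ with eigenvalue in $[E,\frac54E]$ satisfies*
$$\int_B|\psi|^2\le(\log L)^A\,\frac{|B|}{L^2}\qquad\text{for all Borel sets $B$ with }|B|\ge L^{-10}.$$
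*Every interval $J\subset[E,\frac54E]$ with $|J|\ge(\log L)^AL^{-2}$ satisfies $N_L(J)=\frac{|J|}{4\pi}\big(1+O(\frac1{\log L})\big)$.*

The second theorem describes the shape of an eigenfunction. We formulate Berry's conjecture through the view from a random point, as in Abért, Bergeron and Le Masson [1].

**Theorem 1.2.** *Assume (1.1). Let $\psi$ be a measurably chosen real normalized eigenfunction whose eigenvalue is closest to $E$, and let $B_L\subset\mathbb T_L$ be deterministic Borel sets.*

*(i) $\int_{B_L}\psi^2-|B_L|/L^2\to0$ in probability.*

*(ii) Suppose also that $\log E/\log\log L\to\infty$ and $|B_L|\ge L^2/\log L$. Let $x$ be an independent uniform point of $B_L$. Conditionally on $\xi$, the finite-dimensional distributions of*
$$\big(L\,\psi(x+h/\sqrt E)\big)_{h\in\mathbb R^2}$$
*converge in probability to those of the centered Gaussian field with covariance $J_0(|h-h'|)$, where $J_0$ is the Bessel function.*

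Theorem 1.1(ii) is proved in Section 3, Theorem 1.2 in Section 4 and Theorem 1.1(i) in Section 5.

The proof has three steps. In the first, we switch on the noise as a Brownian motion and follow the Green function $G$ along a characteristic. We regard $|G(x,y)|^2$ as the conductances of an electrical network. Its Laplacian solves a logistic equation, with errors that are small *relative to the Laplacian itself*. The error from long wavelengths is governed by the effective resistance, which has order $E^{-1}\log L$. This is why exponentially large tori can be reached. Control of the Laplacian in turn improves the pointwise bound on $G$.

In the second step we prove that spatial averages of products of eigenfunctions obey Wick's formula. The tensor that measures the failure of this formula has small resolvent norms at a mesoscopic energy scale. These norms grow only by logarithmic factors along the rest of the flow.

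In the third step we use Wick's formula for four eigenfunctions. It says that the last small portion of the white noise acts on nearby eigenfunctions as a GOE matrix. We can then apply the theorem of Landon, Sosoe and Yau [16] on Dyson Brownian motion.

**Remark 1.3.** The flow along characteristics comes from random matrix theory, see von Soosten and Warzel [22]. Dubova and Yang [8] and Yau and Yin [25] applied it to $|G|^2$ for band matrices. The closest result of that kind is due to Dubova, Yang, Yau and Yin [9], who proved delocalization and universality for two-dimensional band matrices of size polynomial in the band width. Matrix concentration was used for random Schrödinger operators in [6]. Comparing Laplacians by matrix concentration and effective resistances is an idea of Spielman and Srivastava [23]. We know [19, 20] only from their abstracts and have not compared methods.

**Remark 1.4.** The operator in [17] is $-\frac12\Delta-\xi$ with Dirichlet boundary conditions. The normalization is immaterial by scaling, but our proof does use periodic boundary conditions. We do not obtain the predicted exponent $A=1$.

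**Structure of the paper.** Section 2 replaces $\mathcal H_L$ by a finite matrix. Section 3 contains the Green function estimates, Section 4 Wick's formula and Section 5 the eigenvalue statistics. Appendices A and B prove two technical statements from Section 2.

**Notation.**

- $K=\log L$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le K^Cb$ with $C$ independent of $A$. We take $A$ large compared with all such exponents, and then $L$ large.
- An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(L^{-D})$ for every $D$.
- $\|\cdot\|$ is the operator norm, $\|\cdot\|_{\rm HS}$ the Hilbert–Schmidt norm and $\|\cdot\|_p$ the $L^p$ norm.
- $B\circ B'$ is the pointwise product of two kernels. Functions also act as multiplication operators.

## 2 Reduction to a finite matrix

Fix a smooth radial function $0\le\theta\le1$ that equals $1$ for $|p|\le1$ and $0$ for $|p|\ge2$. Set
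$$\xi_\epsilon=\theta(-i\epsilon\nabla)\xi,\qquad c_\epsilon=L^{-2}\sum_p\frac{\theta(\epsilon p)^2}{1+|p|^2},$$
where $p$ runs over the dual lattice. The operator $\mathcal H_L$ is the norm resolvent limit, in probability, of $-\Delta+\xi_\epsilon+c_\epsilon$ [3].

Let $P_\Lambda$ project onto the frequencies $|p|\le\Lambda$. On its range define
$$H^\Lambda=P_\Lambda(-\Delta+\xi)P_\Lambda+c^\Lambda,\qquad c^\Lambda=L^{-2}\sum_{|p|\le\Lambda}(1+|p|^2)^{-1}.$$

**Proposition 2.1.** *For $\Lambda=L^{400}$, w.o.p. $\|(\mathcal H_L-i)^{-1}-(H^\Lambda-i)^{-1}P_\Lambda\|\le L^{-100}$.*

The proof is in Appendix A. By the spectral theorem, it has the following consequence.

**(T)** A normalized eigenfunction of either operator, with eigenvalue $\lambda\in[0,L^2]$, is within $L^{-50}$ of the span of the eigenfunctions of the other operator with eigenvalues within $L^{-40}$ of $\lambda$.

We will only consider intervals where $H^\Lambda$ has at most $L^5$ eigenvalues. There, (T) and a comparison of dimensions bound the number of eigenvalues of either operator in an interval by that of the other in its $L^{-40}$-neighbourhood.

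We now dilate space by $\sqrt E$ and set
$$\gamma=E^{-1/2},\qquad\mathcal V=L^2E.$$
The new torus has area $\mathcal V\le L^4$, and (1.1) becomes
$$\gamma^2\le K^{-A},\qquad\gamma^4\mathcal V\ge K^A.\tag{2.1}$$
Let $P=P_{\gamma\Lambda}$ and let $\xi_t$ be a cylindrical Brownian motion on the new torus. Then $E^{-1}(H^\Lambda-c^\Lambda)$ becomes $H_1$, where
$$H_t=P(-\Delta+\gamma\xi_t)P,\qquad0\le t\le1.$$
The energy $E$ becomes $E_*=1-c^\Lambda/E=1+O(K\gamma^2)$. With $R=(1-\Delta)^{-1}$, the argument for (A.1) below gives, w.o.p.,
$$\sup_{t\le1}\|R^{1/2}P\xi_tPR^{1/2}\|\prec1.\tag{2.2}$$

The law of $(H_t)$ involves only integrals of products of four functions in $\operatorname{Ran}P$. These integrals equal their Riemann sums on a uniform grid of mesh about $L^{-500}$. We may therefore realize $\xi_t$ by independent Brownian motions on this grid. Integrals against the noise, and all integrals in the proof of Theorem 3.1, are such Riemann sums. Thus all operators there are matrices of size at most $L^C$. Functions of $H_t$ are extended by zero on the complement of $\operatorname{Ran}P$. Their kernels are $B(x,y)=\langle e_x,Be_y\rangle$, where $e_x=P\delta_x$.

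Let $M_w(x-y)$ be the kernel of $(H_0-w)^{-1}$ and let $m(w)=M_w(0)$. Set
$$\mathbb W=\{w:\ \tfrac14\le\operatorname{Re}w\le4,\ \tfrac1{10}\gamma^2\le\operatorname{Im}w\le2\gamma^2\}.$$
The next lemma is proved in Appendix B.

**Lemma 2.2.** *The following bounds hold uniformly in $w\in\mathbb W$.*

*(i) $\operatorname{Im}m=\frac14+O(\gamma^2)$, $|m'|\le C$ and $\|M_w\|_\infty+\|M_w\|_4\prec1$.*

*(ii) Convolution with the function $M_w^2$ has norm at most $C/\gamma$.*

*(iii) The probability density $\mathsf p=|M_w|^2/\|M_w\|_2^2$ satisfies*
$$1-\hat{\mathsf p}(q)\asymp\min(1,\gamma^{-4}|q|^2),\qquad\int|x|^2\mathsf p(x)\,dx\le C\gamma^{-4}.$$

Finally we recall the matrix martingale inequality, see Tropp [24] and, for continuous time, Bacry, Gaïffas and Muzy [4]. Let $N_t=\sum_k\int_0^tB_k\,d\beta_k$, with adapted $d\times d$ matrices $B_k$ and independent Brownian motions $\beta_k$. Put
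$$\sigma_t^2=\int_0^t\Big\|\sum_k(B_k^*B_k+B_kB_k^*)\Big\|\,ds.$$
Then $\mathbb P(\exists t:\|N_t\|\ge u,\ \sigma_t\le\sigma)\le2d\,e^{-u^2/(2\sigma^2)}$. If $d,\sigma_1\le L^C$, a union bound over dyadic $\sigma$ gives, w.o.p.,
$$\|N_t\|\prec\sigma_t+L^{-50}\qquad\text{for all }t\le1.\tag{2.3}$$
We apply this to at most $L^C$ martingales at once. The term $L^{-50}$ is always negligible and will be omitted.

## 3 Estimates of the Green function

Write $G_t(z)=(H_t-z)^{-1}$. Fix $w\in\mathbb W$ and abbreviate $m=m(w)$, $\varrho=\operatorname{Im}m$ and $M=(H_0-w)^{-1}$. The *characteristic* starting at $w$ is
$$z_t=w-\gamma^2tm,\qquad\eta_t=\operatorname{Im}z_t.$$
We use the clock $\tau=\log(\eta_0/\eta_t)$, for which $d\tau=\gamma^2\varrho\,dt/\eta$. The diffusion length $\ell$ and the error parameter $\Psi$ are defined by
$$\ell^2=\frac1{\gamma^2\eta},\qquad\Psi^2=\gamma^2+\frac1{\mathcal V\eta},\qquad\text{so that}\quad\eta\Psi^2=\ell^{-2}+\mathcal V^{-1}.$$
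Both increase with $t$. For $G=G_t(z_t)$, Itô's formula gives
$$dG=-\gamma\,G\,d\xi\,G+\gamma^2\,GDG\,dt,\qquad D(x)=G(x,x)-m.\tag{3.1}$$

We introduce the symmetric kernels
$$S(a,b)=\frac\eta\varrho|G(a,b)|^2,\qquad S^+(a,b)=\frac\eta\varrho G(a,b)^2.$$
Since $\eta GG^*=\operatorname{Im}G$, the row sums of $S$ are $\mathsf d(a)=\operatorname{Im}G(a,a)/\varrho$. For a real symmetric kernel $B$, define its Laplacian by
$$(\mathcal L[B]f)(a)=\int B(a,b)\big(f(a)-f(b)\big)\,db,$$
and put $\mathcal L=\mathcal L[S]=\mathsf d-S$.

At time zero, $\mathcal L$ is the Fourier multiplier $l=1-\hat{\mathsf p}$. Let $\bar{\mathcal L}$ solve $\partial_\tau\bar{\mathcal L}=\bar{\mathcal L}-\bar{\mathcal L}^2$ with this initial value. By Lemma 2.2,
$$\bar{\mathcal L}(q)=\frac{e^\tau l}{1+(e^\tau-1)l}\asymp\min(1,\ell^2|q|^2),\qquad1-\bar{\mathcal L}(q)=\frac{\hat{\mathsf p}}{1+(e^\tau-1)l}.\tag{3.2}$$
We need two consequences. Splitting the sum at $|q|=\gamma^2$ gives
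$$\frac1{\mathcal V}\sum_q|1-\bar{\mathcal L}(q)|^2\le C\big(\mathcal V^{-1}+\ell^{-2}+e^{-2\tau}\|\mathsf p\|_2^2\big)\prec\eta\Psi^2.\tag{3.3}$$
Since $\mathcal V^{-1}\sum_{0<|q|\le1}|q|^{-2}\le CK$, every mean-zero function $y$ satisfies the resistance bound
$$\langle y,\bar{\mathcal L}^{-1}y\rangle\le C\|y\|_2^2+CK\gamma^2\eta\,\|y\|_1^2.\tag{3.4}$$

**Theorem 3.1.** *There is an absolute constant $A_0$ with the following property. For each $w\in\mathbb W$, w.o.p., for all $a,b$ and all $t\le1$ with $\mathcal V\eta_t\ge K^{A_0}$,*
$$|(G-M)(a,b)|\prec\Psi,\qquad\|S(a,\cdot)\|_2\prec\sqrt\eta\,\Psi,\qquad\|S-(1-\bar{\mathcal L})\|+\|S^+\|\prec\Psi^{1/2}.$$

*Proof.* In this proof the exponents in $\prec$ do not depend on $A_0$, and $A\ge A_0$. Thus $\Psi^2\le2K^{-A_0}$ and $\tau\le CK$. On mean-zero functions set
$$X=\bar{\mathcal L}^{-1/2}(\mathcal L-\bar{\mathcal L})\bar{\mathcal L}^{-1/2}.$$
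We stop the process when one of the inequalities
$$\max_{a,b}|(G-M)(a,b)|\le\Psi^{0.9},\qquad\|X\|\le\Psi^{0.4},\qquad\|S^+\|\le\Psi^{0.4}\tag{3.5}$$
first becomes an equality. They are strict at time zero by Lemma 2.2(ii). We show that w.o.p. all three improve up to the stopping time.

Write $g_a=G(a,\cdot)$ and $M_a=M(a,\cdot)$. Under (3.5) we have $\mathsf d=1+O(\Psi^{0.9})$, $\|g_a\|_2^2\le C/\eta$ and $\|G\|\le1/\eta$. Hence $\|Gv\|_\infty\le C\eta^{-1/2}\|v\|_2$, and by interpolation $\|Gv\|_4\le C\eta^{-3/4}\|v\|_2$. Since $\eta^{1/4}\le C\Psi^{1/2}$, we obtain for every $v$
$$\|g_a\cdot Gv\|_2\le\|M_a\|_4\|Gv\|_4+\Psi^{0.9}\|Gv\|_2\prec\frac{\Psi^{1/2}}\eta\|v\|_2.\tag{3.6}$$
We also have
$$|(GDG)(a,b)|\le C\eta^{-1}\|D\|_\infty,\qquad\|(GDG)(a,\cdot)\|_2\le C\eta^{-3/2}\|D\|_\infty.\tag{3.7}$$

*Step 1: the kernel $S^+$.* Itô's formula gives
$$dS^+=\big(-S^++(S^+)^2\big)d\tau+\frac{2\eta}\varrho\,G\circ dG,$$
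where the square is an operator product. By (3.7) and Schur's test, the drift of the last term has norm $O(\Psi^{0.9})\,d\tau$. The coefficient $B_x$ of $d\xi(x)$ is a symmetric kernel, and
$$(B_xf)(a)=-\frac{2\gamma\eta}\varrho\,g_a(x)\,\big(G(g_af)\big)(x).$$
By (3.6),
$$\int\|B_xf\|_2^2\,dx\prec\gamma^2\Psi\int\|g_af\|_2^2\,da\prec\frac{\gamma^2}\eta\Psi\|f\|_2^2.$$
So the martingale part is $O_\prec(\Psi^{1/2})$ by (2.3). The term $-S^+$ is a damping and $\|(S^+)^2\|\le\Psi^{0.8}$. Therefore
$$\|S^+\|\prec\Psi^{1/2}.\tag{3.8}$$

*Step 2: the Laplacian.* In the same way,
$$dS=(-S+S^2)\,d\tau+\frac{2\eta}\varrho\operatorname{Re}(\bar G\circ dG).\tag{3.9}$$
We apply $\mathcal L[\cdot]$ and estimate each term as a quadratic form.

The nonnegative kernels $S^2$ and $S\mathsf d^{-1}S$ have pointwise ratio $1+O(\Psi^{0.9})$. The second has row sums $\mathsf d$, so its Laplacian is $2\mathcal L-\mathcal L\mathsf d^{-1}\mathcal L$. Since $0\le\mathcal L^2\le C\mathcal L$, it follows that
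$$\pm\big(\mathcal L[S^2]-2\mathcal L+\mathcal L^2\big)\le C\Psi^{0.9}\mathcal L.$$

For real $f$ we have $\langle f,\mathcal Lf\rangle=\frac\eta{2\varrho}\|[f,G]\|_{\rm HS}^2$. Since $D$ commutes with $f$,
$$[f,GDG]=[f,G]DG+GD[f,G].$$
Hence the drift of $G$ contributes at most $C\Psi^{0.9}\langle f,\mathcal Lf\rangle\,d\tau$ in absolute value.

The coefficient of $d\xi(x)$ in $d\mathcal L$ is the real symmetric operator
$$(B_xf)(a)=-\frac{2\gamma\eta}\varrho\operatorname{Re}\big[g_a(x)(Gv_a)(x)\big],\qquad v_a(b)=\bar G(a,b)\big(f(a)-f(b)\big).$$
Here $B_xf$ has mean zero, and $\int\|v_a\|_2^2\,da=2\varrho\eta^{-1}\langle f,\mathcal Lf\rangle$. From (3.6), and from the Cauchy–Schwarz inequality in $a$, we get respectively
$$\int\|B_xf\|_2^2\,dx\prec\frac{\gamma^2}\eta\Psi\langle f,\mathcal Lf\rangle,\qquad\int\|B_xf\|_1^2\,dx\le\frac{C\gamma^2}{\eta^2}\langle f,\mathcal Lf\rangle.$$
Now (3.4), $\gamma^2\le\Psi$ and $\mathcal L\le2\bar{\mathcal L}$ give
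$$\int B_x\bar{\mathcal L}^{-1}B_x\,dx\le K^C\,\frac{\gamma^2}\eta\,\Psi\,\bar{\mathcal L}.$$
By (2.3), the martingale $N$ with coefficients $\bar{\mathcal L}^{-1/2}B_x\bar{\mathcal L}^{-1/2}$ satisfies $\|N\|\prec\Psi^{1/2}$.

Since $\partial_\tau\bar{\mathcal L}^{-1/2}=-\frac12(1-\bar{\mathcal L})\bar{\mathcal L}^{-1/2}$, these computations combine to
$$dX=\Big(-\tfrac12(\bar{\mathcal L}X+X\bar{\mathcal L})-X\bar{\mathcal L}X+O(\Psi^{0.9})\Big)d\tau+dN,\qquad X_0=0.$$
The linear part generates contractions because $\bar{\mathcal L}\ge0$. Duhamel's formula for $X-N$ yields
$$\|X\|\prec\Psi^{1/2},\qquad\text{and hence}\qquad\|S-(1-\bar{\mathcal L})\|\prec\Psi^{1/2}.\tag{3.10}$$

*Step 3: the rows of $S$.* Let $u=S(a,\cdot)$, so that $\|u\|_1\le2$ and $\|u\|_2=\frac\eta\varrho\|g_a\|_4^2$. By (3.5), $\|g_a-M_a\|_4^4\le C\Psi^{1.8}/\eta$. Also $\|M_a\|_4^4\prec\Psi^2/\eta$. This gives the preliminary bound $\|u\|_2\prec\sqrt\eta\,\Psi^{0.9}$. One application of $S$ improves it, because (3.3) and (3.10) give
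$$\|S^2(a,\cdot)\|_2=\|Su\|_2\prec\sqrt\eta\,\Psi\|u\|_1+\Psi^{1/2}\|u\|_2\prec\sqrt\eta\,\Psi.\tag{3.11}$$

Write $G-M=Y+F$, where $Y$ is the martingale in (3.1) and $F$ is the integrated drift. The quadratic variation of $Y$ is expressed by $S^2$, so (2.3) gives
$$|Y_t(a,b)|^2\prec\int_0^t\eta_s^{-1}S_s^2(a,b)\,d\tau_s.\tag{3.12}$$
By Minkowski's inequality and (3.11), $\|Y(a,\cdot)\|_4^2\prec\Psi/\sqrt\eta$. By (3.7),
$$\|F(a,\cdot)\|_4^2\le\|F(a,\cdot)\|_\infty\|F(a,\cdot)\|_2\prec\Psi^{1.8}/\sqrt\eta.$$
Thus $\|g_a\|_4^2\prec\Psi/\sqrt\eta$. Using $S^2(a,b)\le\|S(a,\cdot)\|_2\|S(b,\cdot)\|_2$ in (3.12), we conclude that
$$\|S(a,\cdot)\|_2\prec\sqrt\eta\,\Psi,\qquad|Y(a,b)|\prec\Psi.\tag{3.13}$$

*Step 4: a contraction in the supremum norm.* We claim that
$$\|S_t^+S_s^+\|_{L^\infty\to L^\infty}\prec\Psi_t^{1/4}\qquad\text{for }s\le t.\tag{3.14}$$
Fix $a$ and a dyadic number $r\asymp\ell_t\Psi_t^{-1/4}$. If $r\ge\sqrt{\mathcal V}/10$, set $\chi=0$. Otherwise let $0\le\chi\le1$ be a smooth cutoff on scale $r$ that vanishes within distance $r$ of $a$ and equals one beyond distance $2r$. In both cases $\|1-\chi\|_2\le C\min(r,\sqrt{\mathcal V})$. For $|h|\le1$, (3.8) and (3.13) give
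$$|(S_t^+S_s^+h)(a)|\le(S_tS_s\chi)(a)+\|S_t(a,\cdot)\|_2\,\|S_s^+\|\,\|1-\chi\|_2\le(S_tS_s\chi)(a)+O_\prec(\Psi_t^{1/4}).$$

It remains to bound the first term when $\chi\ne0$. In that case $\|S_s(a,\cdot)\|_2\prec1/\ell_s$ for all $s\le t$. In two dimensions, (3.2) gives $\|\bar{\mathcal L}_s^{1/2}\chi\|_2\le C\ell_s$ and $\|\bar{\mathcal L}_s\chi\|_2\le C\ell_s^2/r$. By (3.10),
$$\|\mathcal L_s\chi\|_2\prec\ell_s\Psi_t^{1/4}.\tag{3.15}$$
Put $\varphi_s=(S_s\chi)(a)$. Lemma 2.2(iii) gives $\varphi_0\le C\gamma^{-4}r^{-2}\le C\Psi_t^{1/2}$. We estimate the three contributions to $d\varphi$ in (3.9).

- Since $(S-1)\chi=-\mathcal L\chi+(\mathsf d-1)\chi$, (3.15) shows that $(S(S-1)\chi)(a)\prec\Psi_t^{1/4}$.
- The drift of $G$ contributes $O(\Psi^{0.9})\,d\tau$, by (3.7).
- The quadratic variation is at most $C\gamma^2\eta^2\|g_a\cdot G(\chi\bar g_a)\|_2^2\,dt\prec\Psi\,d\tau$, by (3.6).

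Hence $\varphi_t\prec\Psi_t^{1/4}$. Finally $S_s\chi=\mathsf d_s\chi-\mathcal L_s\chi$, so
$$(S_tS_s\chi)(a)\le2\varphi_t+\|S_t(a,\cdot)\|_2\|\mathcal L_s\chi\|_2\prec\Psi_t^{1/4}.$$
This proves (3.14).

*Step 5: conclusion.* The diagonal of (3.1) reads
$$D_t(a)=Y_t(a,a)+\int_0^t(S_s^+D_s)(a)\,d\tau_s.$$
Substitute this identity into itself once. The absolute row sums of $S^+$ are at most $2$, so (3.13) and (3.14) give
$$\|D\|_\infty\prec\Psi+\Psi^{1/4+0.9}\prec\Psi.$$
By (3.7), $|F(a,b)|\prec\Psi$, and therefore $|(G-M)(a,b)|\prec\Psi$. For large $A_0$, this bound, (3.8) and (3.10) are strictly stronger than (3.5). By continuity, w.o.p. the process is never stopped. ∎

From now on $A_0$ is fixed, and the exponents in $\prec$ may depend on it. Set
$$\mathbb S=\{z:\ \tfrac12\le\operatorname{Re}z\le2,\ K^{A_0}/\mathcal V\le\operatorname{Im}z\le\gamma^2\}.$$
For $z\in\mathbb S$ and $t\in[\frac12,1]$, the equation $w=z+\gamma^2tm(w)$ has a unique solution $w\in\mathbb W$, by Lemma 2.2(i) and the contraction principle. It satisfies $|w-z|\prec\gamma^2$.

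**Corollary 3.2.** *W.o.p. the following bounds hold for all $t\in[\frac12,1]$ and $z\in\mathbb S$, with $G=G_t(z)$ and $\eta=\operatorname{Im}z$. For all points $x,y$ of the torus,*
$$|G(x,y)-M_w(x-y)|\prec\Psi,\qquad\iint|G(x,y)|^4\,dx\,dy\prec\frac{\mathcal V\Psi^2}\eta.\tag{3.16}$$
*For all real $f$ of mean zero,*
$$\operatorname{tr}(f\operatorname{Im}G\,f\operatorname{Im}G)\prec\frac{\Psi^{1/2}+\gamma^2\mathcal V\eta}\eta\,\|f\|_2^2.\tag{3.17}$$

*Proof.* Apply Theorem 3.1 on a polynomially fine net of $\mathbb W$ and use Lipschitz continuity in $w$. The kernels are trigonometric polynomials of degree far below the inverse mesh, so pointwise bounds extend from the grid to the torus. The trace in (3.17) equals $\frac\varrho{2\eta}\langle f,(S-\operatorname{Re}S^+)f\rangle$. For $q\ne0$, (2.1) and (3.2) give $|1-\bar{\mathcal L}(q)|\le C\mathcal V/\ell^2=C\gamma^2\mathcal V\eta$. ∎

Let $\lambda_i$ and $\psi_i$ be the eigenvalues and real orthonormal eigenfunctions of $H_t$. We put $\phi_i=\sqrt{\mathcal V}\psi_i$ and $\langle f\rangle=\mathcal V^{-1}\int f$. We call a fixed bounded, compactly supported real function $\omega$ on $\mathbb R^2$ *anisotropic* if its average vanishes on every circle centered at the origin.

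**Lemma 3.3.** *W.o.p. the following statements hold for all $t\in[\frac12,1]$.*

*(i) If $z\in\mathbb S$ and $\frac23\le\operatorname{Re}z\le\frac53$, then $|H_t-z|^{-1}(x,x)\prec1$.*

*(ii) If $J\subset[\frac34,\frac32]$ is an interval of length $u/\mathcal V$ with $0\le u\le1/\gamma$, then*
$$\sum_{\lambda_i\in J}\phi_i(x)^2=\frac u{4\pi}+O_\prec(1+u^{2/3}).$$

*(iii) Let $F(z)$ be either $G_t(z)(x,y)-G_t(z)(x+h,y+h)$ or $\int\omega(h)G_t(z)(x,x+h)\,dh$, with $\omega$ anisotropic. If $\operatorname{Im}z\ge K^{A_0}/\mathcal V$ and $|\operatorname{Re}z-1|\le\frac1{10}+4\operatorname{Im}z$, then*
$$F(z)\prec\gamma^{1/2}+(\mathcal V\operatorname{Im}z)^{-1/2}.$$

*Proof.* (i) By (3.16), the measure $\sum_i\psi_i(x)^2\delta_{\lambda_i}$ gives mass at most $C|J|$ to each interval $J\subset[\frac12,2]$ of length at least $K^{A_0}/\mathcal V$. So the eigenvalues in $[\frac12,2]$ contribute $O(K)$. By (2.2), $H_t+1\ge\frac12(H_0+1)$. The other eigenvalues therefore contribute at most $C(H_0+1)^{-1}(x,x)\le CK$.

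(ii) By monotonicity we may assume $u\ge K^{2A_0}$. Integrate $\pi^{-1}\operatorname{Im}G_t(\lambda+i\eta)(x,x)$ over $\lambda\in J$, with $\eta=u^{2/3}/\mathcal V$. By (3.16), the result is $\frac{|J|}{4\pi}+O_\prec(\eta)$. The function $1_J(\lambda)$ differs from its Poisson smoothing by at most $C\eta\sum_{e\in\partial J}|\lambda-e-i\eta|^{-1}$. By (i), this causes a further error $O_\prec(\eta)$.

(iii) Both expressions are $O(L^{-50})$ for free kernels, which are translation invariant and radial up to a negligible error (Appendix B). For $\operatorname{Im}z\le\gamma^2$ the claim thus follows from (3.16). For $\operatorname{Im}z\ge\gamma^2$ and $|\operatorname{Re}z|\le2+4\operatorname{Im}z$, the resolvent identity and (2.2) give
$$F(z)\prec\gamma\,(1+|z|)^2(\operatorname{Im}z)^{-2}.$$
This settles the case $\operatorname{Im}z\ge c$, for any fixed $c>0$. On the rectangle $[\frac12,2]\times[\gamma^2,1]$ we have $F\prec\gamma^{-3}$, and on its bottom side $F\prec\gamma$. For small $c$, the bottom side has harmonic measure at least $\frac78$ from each remaining point $z$. Subharmonicity of $\log|F|$ gives $F(z)\prec\gamma^{7/8-3/8}$. ∎

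*Proof of Theorem 1.1(ii).* Lemma 3.3(ii) with $u=1$ shows that a normalized combination of eigenfunctions of $H_1$ from a window of length $1/\mathcal V$ is $O_\prec(\mathcal V^{-1/2})$ pointwise. Together with (T), this proves the first statement. For the second, cut the interval into pieces with $\frac12K^{A/2}\le u\le K^{A/2}$, average Lemma 3.3(ii) over $x$, and use (T). ∎

## 4 Wick's formula for eigenfunctions

Fix $j\ge1$. In this section the exponents in $\prec$ may depend on $j$. For a deterministic real function $|f|\le1$ and points $h_1,\dots,h_j$, define a multilinear form on $\operatorname{Ran}P$ by
$$T(u_1,\dots,u_j)=\Big\langle f\prod_\alpha u_\alpha(\cdot+h_\alpha)\Big\rangle-\langle f\rangle\sum_{\pi}\prod_{\{\alpha,\beta\}\in\pi}\big\langle u_\alpha(\cdot+h_\alpha)\,u_\beta(\cdot+h_\beta)\big\rangle.\tag{4.1}$$
The sum runs over the pairings of $\{1,\dots,j\}$ and is empty for odd $j$. For $j=2$ and anisotropic $\omega$ we also allow
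$$T(u_1,u_2)=\int\omega(h)\,\langle u_1\,u_2(\cdot+h)\rangle\,dh.\tag{4.2}$$

**Theorem 4.1.** *There is a constant $A_j$ such that, for $t_1\in[\frac34,1]$ and $K^{A_j}\le n\le1/\gamma$, the eigenfunctions of $H_{t_1}$ satisfy*
$$\mathbb E\sum_{i_1,\dots,i_j\in I}T(\phi_{i_1},\dots,\phi_{i_j})^2\prec n^j\gamma^{1/2},\qquad I=\{i:\ \mathcal V|\lambda_i-E_*|\le n\}.$$

We first set up the norms used in the proof. Let $z_t$ be the characteristic with $z_{t_1}=E_*+in/\mathcal V$, and let $m$ be its parameter. Define $t_0$ by $\mathcal V\eta_{t_0}=1/\gamma$. By (2.1), $t_0\ge\frac12$, and on $[t_0,t_1]$ we have
$$n\le\mathcal V\eta\le\gamma^{-1},\qquad\eta\le\gamma^3,\qquad\mathcal V\gamma^{-2}\le\eta^{-2}.\tag{4.3}$$
Define a weight and a cone by
$$W=|H_t-z_t|^{-1},\qquad\mathbb D_t=\{z:\ 4|\operatorname{Im}z|\ge\eta_t+|\operatorname{Re}(z-z_t)|\}.$$
For $z\in\mathbb D_t$ we have $|G_t(z)|\le CW$. Thus $G_t(z)=W^{1/2}UW^{1/2}$ with $\|U\|\le C$.

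For a $k$-linear form $B$ put
$$\|B\|_t^2=\sum_{i_1,\dots,i_k}|B(\psi_{i_1},\dots,\psi_{i_k})|^2\prod_\alpha|\lambda_{i_\alpha}-z_t|^{-1}.$$
This is the squared Hilbert–Schmidt norm of $B$ composed with $W^{1/2}$ in each argument. To *contract* two arguments with an operator $Q$ means to form $\sum_{i,i'}\langle\psi_i,Q\psi_{i'}\rangle B(\dots,\psi_i,\dots,\psi_{i'},\dots)$. Finally let
$$\mathcal J_kf=\int f(x)\,(W^{1/2}e_x)^{\otimes k}\,dx.$$

**Lemma 4.2.** *W.o.p., for all $t\in[t_0,t_1]$,*
$$\|\mathcal J_k\|^2\prec\frac1\eta\quad(k\le3),\qquad\|\mathcal J_2|_{1^\perp}\|^2\prec\frac{n^{-1/12}}\eta,\qquad\|\mathcal J_41\|\prec\frac1\eta.\tag{4.4}$$
*Moreover, let $z\in\mathbb D_t$ with $\operatorname{Im}z>0$, $G=G_t(z)$, $D(x)=G(x,x)-m$ and $Q=W^{-1/2}GDGW^{-1/2}$. Then*
$$\|Q\|\prec\frac{n^{-1/2}}\eta,\qquad\|Q\|_{\rm HS}\prec\frac1\eta.\tag{4.5}$$

*Proof.* The kernel of $\mathcal J_k^*\mathcal J_k$ is $W(x,y)^k$. By Schur's inequality for entrywise products, its norm is at most $\|W\|\max_xW(x,x)^{k-1}$. This is $O_\prec(1/\eta)$ by Lemma 3.3(i).

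For the second bound, split $W=W_1+W_2$ according to whether $|H_t-z_t|\le\rho\eta$. Then $0\le W_1\le\rho\operatorname{Im}G_t(z_t)$ and $\|W_2\|\le1/(\rho\eta)$. For real $f$ of mean zero, (3.17) and (4.3) give
$$\|\mathcal J_2f\|^2=\operatorname{tr}(fWfW)\le\operatorname{tr}(fW_1fW_1)+2\|W_2\|\operatorname{tr}(fWf)\prec\frac{\rho^2n^{-1/4}+\rho^{-1}}\eta\|f\|_2^2.$$
Take $\rho=n^{1/12}$.

For the third bound, $\|\mathcal J_41\|^2=\iint W(x,y)^4$. This quantity is increasing in the positive operator $W$, because it is a quadratic form of $W^{\otimes4}$. With $e=\operatorname{Re}z_t$,
$$W\le C\int_\eta^{\gamma^2}\operatorname{Im}G_t(e+iy)\,\frac{dy}y+C\,|G_t(e+i\gamma^2)|.$$
By (3.16) and (4.3), the integral of $|G_t(e+iy)(\cdot,\cdot)|^4$ is $O_\prec(\eta^{-2})$ for each $y$ in the range. By Lemma 3.3(i), the last operator has kernel $O_\prec(1)$ and squared Hilbert–Schmidt norm $O_\prec(\mathcal V\gamma^{-2})$. Minkowski's inequality and (4.3) complete the proof of (4.4).

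For (4.5), put $y=\operatorname{Im}z$. Since $|G|\le CW$ and $\operatorname{tr}|G|\prec\mathcal V$,
$$\|Q\|\le C\|D\|_\infty/y,\qquad\|Q\|_{\rm HS}^2\prec\|D\|_\infty^2\,\mathcal V/y.$$
If $y\le\gamma^2$, then $\|D\|_\infty\prec(\mathcal V\eta)^{-1/2}$ by (3.16) and $|m'|\le C$. If $y>\gamma^2$, we use $\|D\|_\infty\prec1$. In both cases (4.5) follows from (4.3). ∎

*Proof of Theorem 4.1.* A *contraction of order $r$* is a form obtained from $T$ by contracting $r$ disjoint pairs of arguments with resolvents $G_t(\zeta)$, at deterministic points $\zeta\in\mathbb D_t$. Let $q_r$ be the supremum of $\mathbb E\|B\|_t^2$ over $t\in[t_0,t_1]$ and over contractions $B$ of order $r$. Put $q_r=0$ unless $0\le2r\le j$. All quantities below are deterministically bounded by a power of $L$, so exceptional events contribute negligibly.

*Step 1: the initial time.* We show that every contraction satisfies, w.o.p.,
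$$\|B\|_{t_0}^2\prec\gamma^{1/2}.\tag{4.6}$$
The kernels of $W$ and $G_{t_0}(\zeta)$ are $O_\prec(1)$ pointwise. Their mean square over both variables is at most $C\mathcal V^{-2}\operatorname{tr}W^2\prec\gamma$.

Expanding $\|B\|^2_{t_0}$ gives averages of products of these kernels, with one position variable for each bracket $\langle\cdot\rangle$. A term in which some kernel joins two different position variables is $O_\prec(\gamma^{1/2})$, by the Cauchy–Schwarz inequality. If $2r<j$, every term is of this kind.

If $2r=j$, then $B$ is a number, obtained from a pairing $\pi$. In (4.1), the terms belonging to other pairings are small for the reason just given. The term belonging to $\pi$ cancels the first term up to $O_\prec(\gamma^{1/2})$, since by Lemma 3.3(iii) each $G_{t_0}(\zeta)(x+h_\alpha,x+h_\beta)$ is constant in $x$ to that accuracy. For (4.2), Lemma 3.3(iii) applies directly.

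*Step 2: reduction to resolvents.* Fix $t$ and a contraction $B$ of order $r$, and let $k=j-2r$. W.o.p. $\|H_t\|\le L^{801}$, so that
$$W\le C\int_{\eta_t}^{L^{802}}\operatorname{Im}G_t(\operatorname{Re}z_t+iy)\,\frac{dy}y.$$
Up to a power of $K$, it therefore suffices to bound $|\mathbb E\Phi_t|$, where
$$\Phi_t=\big\langle B,\ (G_t(\zeta_1)\otimes\dots\otimes G_t(\zeta_k))\,B\big\rangle,\qquad\operatorname{Re}\zeta_\alpha=\operatorname{Re}z_t,\quad|\operatorname{Im}\zeta_\alpha|\ge\eta_t.$$
We call these $k$ resolvents *rungs*. The resolvents inside the two copies of $B$ are called *loops*.

For $s\in[t_0,t]$, define $\Phi_s$ by replacing $H_t$ with $H_s$ and translating every spectral parameter by $z_s-z_t$, or by its conjugate in the lower half-plane. The loop parameters stay in $\mathbb D_s$, and the rung parameters keep the form displayed above. Each resolvent then satisfies (3.1) or its complex conjugate. By (4.6), $\mathbb E|\Phi_{t_0}|\prec\gamma^{1/2}$.

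*Step 3: the drift of $\Phi_s$.* In each drift term, either one resolvent $G$ is replaced by $\gamma^2GDG$, or two resolvents $G_1,G_2$ are replaced by $G_1e_x\otimes G_1e_x$ and $G_2e_x\otimes G_2e_x$ and the result is integrated against $\gamma^2dx$. Removing a loop leaves a contraction of order $r-1$. We use Lemma 4.2, the factorization $G=W^{1/2}UW^{1/2}$ and the Cauchy–Schwarz inequality. The expectation of each term is then $O_\prec(\gamma^2/\eta_s)$ times the following quantity.

| Resolvents replaced | Estimate used | Bound |
|---|---|---|
| one rung | operator norm in (4.5) | $n^{-1/2}q_r$ |
| one loop | Hilbert–Schmidt norm in (4.5) | $\sqrt{q_{r-1}q_r}$ |
| a loop and a rung | $\mathcal J_3$ and $\mathcal J_1$ | $\sqrt{q_{r-1}q_r}$ |
| one loop in each copy | $\mathcal J_2$ twice | $q_{r-1}$ |
| two loops in one copy | $\mathcal J_41$ | $\sqrt{q_{r-2}q_r}$ |
| two rungs | see below | $n^{-1/12}q_r+n^{-1}q_{r+1}$ |

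The term with two rungs is bounded by expressions of the form
$$C\gamma^2\int\|B(G_1e_x,G_2e_x,\,\cdot\,)\|_s^2\,dx.$$
Split the form-valued function of $x$ into its mean and its mean-zero part. By (4.4), the mean-zero part contributes $O_\prec(\gamma^2n^{-1/12}/\eta)\|B\|_s^2$. The mean contributes $C\gamma^2\mathcal V^{-1}\|B'\|_s^2$, where $B'$ is $B$ contracted with $G_1G_2$.

We can write $G_1G_2=\int G_s(\zeta)\,\mu(d\zeta)$, with a deterministic measure $\mu$ on $\mathbb D_s$ of total variation at most $C/\eta$. If $|\zeta_1-\zeta_2|\ge\eta/4$, this is the resolvent identity. Otherwise it is Cauchy's formula on the circle of radius $\eta/2$ about $\zeta_1$. Hence $\mathbb E\|B'\|_s^2\le C\eta^{-2}q_{r+1}$. As $\mathcal V\eta\ge n$, this gives the last line of the table.

*Step 4: conclusion.* The martingale part of $\Phi$ has mean zero, and $\int_{t_0}^{t_1}\gamma^2\eta_s^{-1}ds\le CK$. Let $\bar q=\max_rq_r$. We integrate the drift and absorb the factors $\sqrt{q_r}$ by Young's inequality, obtaining
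$$q_r\prec\gamma^{1/2}+n^{-1/12}\bar q+q_{r-1}+q_{r-2}.$$
Induction on $r$ gives $\bar q\prec\gamma^{1/2}+n^{-1/12}\bar q$. If $A_j$ is large, the last term can be absorbed, so $q_0\prec\gamma^{1/2}$. Finally, $|\lambda_i-z_{t_1}|\le2n/\mathcal V$ for $i\in I$. The sum in the theorem is therefore at most $(2n)^j\|T\|_{t_1}^2$. ∎

*Proof of Theorem 1.2.* Take $t_1=1$, and let $n$ be a large enough power of $K$, depending on $j$. By Lemma 3.3(ii), w.o.p. $H_1$ has an eigenvalue within $n/(2\mathcal V)$ of $E_*$. By (T), the function $L\psi(\cdot/\sqrt E)$ is then within $CL^{-50}$, in root mean square, of some $\phi=\sum_{i\in I}c_i\phi_i$ with $\sum c_i^2=1$. Theorem 4.1 and the Cauchy–Schwarz inequality give, with probability tending to one,
$$T(\phi,\dots,\phi)\prec\gamma^{1/4}.\tag{4.7}$$
Let $f$ be the indicator of the dilated set $\sqrt E\,B_L$. The case $j=2$, $h_1=h_2=0$ proves (i).

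Under the hypothesis of (ii), $K^C\gamma\to0$ for every $C$. So (4.7) applies for every $j$ and its right side is $o(\langle f\rangle)$. Thus all mixed moments of $\phi(x+h)$, for $x$ uniform on $\sqrt E\,B_L$, obey Wick's formula asymptotically, with covariance $c(h)=\langle\phi\,\phi(\cdot+h)\rangle$.

It remains to identify $c$. It is the Fourier transform of a probability measure on frequencies. By (2.2) and the eigenvalue equations, $\langle|R^{1/2}(-\Delta-1)\phi|^2\rangle\prec\gamma^2$, so this measure concentrates on the unit circle. Applying (4.7) to (4.2), for a countable dense family of $\omega$, shows that every subsequential limit of $c$ is radial. Hence $c(h)\to J_0(|h|)$ in probability. The method of moments proves (ii). ∎

## 5 Eigenvalue statistics

We use the following special case of the fixed energy universality of Dyson Brownian motion.

**Theorem 5.1** (Landon, Sosoe and Yau [16, Theorem 2.2]). *Let $U$ be a deterministic real diagonal $N\times N$ matrix with $\|U\|\le1$, and let $m_U(\zeta)=N^{-1}\operatorname{tr}(U-\zeta)^{-1}$. Assume that*
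$$c\le\operatorname{Im}m_U(u+iy)\le C\qquad\text{for }|u|\le N^{-1/4},\quad N^{-1+1/200}\le y\le10.$$
*Let $\sigma\asymp N^{-1+1/100}$ and $|u|\le\frac12N^{-1/4}$. Let $\Gamma$ be a GOE matrix with off-diagonal variance one. Let $\rho$ be the density at $u$ of the free convolution of the spectral measure of $U$ with the semicircle law of variance $\sigma$. Then the correlation functions of the eigenvalues of*
$$N\rho\,\big(U+\sqrt{\sigma/N}\,\Gamma-u\big)$$
*converge vaguely to those of $\mathrm{Sine}_1$.*

Since $\mathrm{Sine}_1$ is determined by its correlation functions, the point processes also converge in law.

We choose the parameters
$$n=\gamma^{-1/100},\qquad\nu=n^{1/100},\qquad\mu=\nu^2,\qquad t_1=1-\frac\nu{\gamma^2\mathcal V}.$$
For large $A$, the number $\nu$ dominates all powers of $K$ that appear below. Write
$$\mathcal V(H_1-E_*)=\mathsf D+Z,\qquad\mathsf D=\mathcal V(H_{t_1}-E_*).$$
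Let $d_i$ be the eigenvalues of $\mathsf D$ and $I=\{i:|d_i|\le n\}$. A subscript $I$ denotes compression to the corresponding spectral subspace, and $Q$ is the projection onto its complement. Conditionally on $H_{t_1}$, the matrix $Z$ is centered Gaussian. In the eigenbasis of $\mathsf D$,
$$\mathbb E[Z_{ij}Z_{kl}\mid H_{t_1}]=\nu\,\langle\phi_i\phi_j\phi_k\phi_l\rangle.\tag{5.1}$$
Let $m$ be the parameter of the characteristic through $E_*+in/\mathcal V$ at time $t_1$.

**Lemma 5.2.** *On an extended probability space there are a GOE matrix $\Gamma$ indexed by $I$ and a standard Gaussian variable $g$, conditionally independent with these laws given $H_{t_1}$, with the following property. Set*
$$\mathsf M=\mathsf D_I+\sqrt\nu\,(\Gamma+g)-\nu\operatorname{Re}m.$$
*With probability tending to one, the eigenvalues of $\mathsf D+Z$ and of $\mathsf M$ in $[-\mu/2,\mu/2]$ agree up to a shift of labels and an error $o(1)$.*

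*Proof.* All estimates below hold with probability tending to one. Put $W=(|\mathsf D|+\mu)^{-1}$. By Lemma 3.3(i), $W(x,x)\prec1/\mathcal V$ and $\operatorname{tr}W\prec1$. The matrix variance of $W^{1/2}ZW^{1/2}$ is
$$\nu\mathcal V\int W(x,x)\,W^{1/2}e_x\otimes W^{1/2}e_x\,dx\le K^C\nu W.$$
Applying (2.3), and then repeating the argument with $n$ in place of $\mu$, we get
$$\|W^{1/2}ZW^{1/2}\|\prec\sqrt{\nu/\mu},\qquad\||\mathsf D|^{-1/2}QZQ|\mathsf D|^{-1/2}\|\prec\sqrt{\nu/n}.\tag{5.2}$$
For $|u|\le\mu$, the block $Q(\mathsf D+Z-u)Q$ is therefore invertible, and its number of negative eigenvalues does not depend on $u$. By (5.2), its Schur complement is
$$\mathsf D_I+Z_I-u-(ZQ\mathsf D^{-1}Z)_I+W^{-1/2}\,O_\prec\big(\sqrt{\nu/n}+\mu/n\big)\,W^{-1/2}.\tag{5.3}$$

*The linear term.* By Theorem 4.1 with $j=4$, the tensor $\langle\phi_i\phi_j\phi_k\phi_l\rangle$ on $I^4$ is within $n^{-20}$, in Hilbert–Schmidt norm, of
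$$\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}+\delta_{ij}\delta_{kl}.$$
This is the covariance of $\Gamma+g$. Also $|I|\le n$ by Lemma 3.3(ii). We couple the two Gaussian matrices through the square roots of their covariances. Since $\|\sqrt{C_1}-\sqrt{C_2}\|\le\|C_1-C_2\|^{1/2}$, we obtain
$$\|Z_I-\sqrt\nu\,(\Gamma+g)\|\le1/n.$$

*The quadratic term.* By (5.1), the conditional mean of $(ZQ\mathsf D^{-1}Z)_{ij}$ is $\nu\langle\phi_i\phi_jb\rangle$, where
$$b(x)=\sum_{k\notin I}\frac{\phi_k(x)^2}{d_k}=\operatorname{Re}G_{t_1}(E_*+in/\mathcal V)(x,x)+\sum_k\phi_k(x)^2F(d_k)$$
and $F(d)=d^{-1}1_{\{|d|>n\}}-d/(d^2+n^2)$.

The function $F$ is odd and has total variation $O(1/n)$. For $|d|>n$ it satisfies $|F|+|dF'|\le Cn^2|d|^{-3}$. Summation by parts and Lemma 3.3(ii) bound the part $|d_k|\le n^2$ of the last sum by $O_\prec(n^{-1/3})$. The remaining part is $O_\prec(n^{-2})$ by Lemma 3.3(i). With (3.16), this gives
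$$\|b-\operatorname{Re}m\|_\infty\prec n^{-1/3}.$$

Each entry of $(ZQ\mathsf D^{-1}Z)_I$ is a Gaussian quadratic form, with conditional variance at most
$$2\nu^2\|\phi_i\|_\infty^2\|\phi_j\|_\infty^2\sum_{k\notin I}d_k^{-2}\prec\nu^2/n.$$
Since $\operatorname{tr}W\prec1$, the centered matrix, multiplied by $W^{1/2}$ on both sides, has mean square Hilbert–Schmidt norm $O_\prec(\nu^2/n)$.

Altogether, (5.3) equals $\mathsf M-u+\mathcal E(u)$, where
$$\pm\mathcal E(u)\le n^{-1/4}(|\mathsf D_I|+\mu)\qquad\text{for all }|u|\le\mu.\tag{5.4}$$

*Comparison of eigenvalues.* The preceding bounds also give $\|W^{1/2}(\mathsf M-\mathsf D_I)W^{1/2}\|=o(1)$. A Neumann series shows that $\operatorname{Im}(\mathsf M-iy)^{-1}\le CW_I$ for $y\ge\mu$. As $\|\mathsf M\|\le2n$,
$$(|\mathsf M|+\mu)^{-1}\le C\int_\mu^{10n}\operatorname{Im}(\mathsf M-iy)^{-1}\,\frac{dy}y\le CK\,W_I.$$
Inverting this inequality and using (5.4), we find
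$$\pm\mathcal E(u)\le\delta\,(|\mathsf M|+\mu),\qquad\delta=CKn^{-1/4}.$$
The right side commutes with $\mathsf M$. Hence the number of negative eigenvalues of (5.3) lies between the numbers of eigenvalues of $\mathsf M$ below $u-4\delta\mu$ and below $u+4\delta\mu$. By additivity of inertia, it differs from the number of eigenvalues of $\mathsf D+Z$ below $u$ by a constant independent of $u$. Since $\delta\mu\to0$, the lemma follows. ∎

*Proof of Theorem 1.1(i).* We condition on $H_{t_1}$ and $g$, and apply Theorem 5.1 with
$$N=|I|,\qquad U=\frac{\mathsf D_I}n,\qquad\sigma=\frac{\nu N}{n^2},\qquad u=\frac{\nu\operatorname{Re}m-\sqrt\nu\,g}n.$$
Then $U+\sqrt{\sigma/N}\,\Gamma-u=\mathsf M/n$.

Averaging Lemma 3.3(ii) over $x$ shows that each interval $J\subset[-n,n]$ of length at least $\nu^{1/4}$ contains $(1+o(1))|J|/4\pi$ of the $d_i$. Thus $N=(1+o(1))\,n/2\pi$, and the spectral measure of $U$ has density $\frac12+o(1)$ on $[-1,1]$ down to the scale $\nu^{1/4}/n$. In particular, the hypotheses of Theorem 5.1 hold with probability tending to one.

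The free convolution has density $\rho=\pi^{-1}\operatorname{Im}m_U(\zeta)$ at $u$, where the subordination point $\zeta$ satisfies
$$\zeta=u+\sigma m_U(\zeta),\qquad N^{-1}\operatorname{tr}|U-\zeta|^{-2}\le1/\sigma.$$
These relations force $|\zeta-u|\le\sqrt\sigma$ and $\operatorname{Im}\zeta\ge c\sigma$. Therefore $\rho=\frac12+o(1)$, and $N\rho/n\to\frac1{4\pi}$.

It follows that the eigenvalues of $\mathsf M/4\pi$ converge in law to $\mathrm{Sine}_1$. By Lemma 5.2, so do those of $\mathcal V(H_1-E_*)/4\pi$. This operator is unitarily equivalent to $L^2(H^\Lambda-E)/4\pi$, and (T) transfers the convergence to $\mathcal H_L$. ∎

## Appendix A. Removal of the frequency cutoff

*Proof of Proposition 2.1.* We work on $\mathbb T_L$ with an arbitrary $\Lambda\ge L^{400}$. The estimates below fail with probability smaller than every power of $\Lambda^{-1}$, and $O^*$ hides powers of $\log\Lambda$.

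Let $H'$ be either $H^{2\Lambda}$ or $-\Delta+\xi_\epsilon+c_\epsilon$ with $\epsilon=1/(2\Lambda)$. Both have the form $P'(-\Delta+\xi')P'+c'$, where $\xi'=\xi_\epsilon$ with $\epsilon=1/(4\Lambda)$ or $1/(2\Lambda)$ respectively. Put $P=P_\Lambda$ and $Q=P'-P$. Then $P\xi'P=P\xi P$.

Write $\xi'=R\xi'-\operatorname{div}\nabla R\xi'$. The Gaussian trigonometric polynomials $R\xi'$ and $\nabla R\xi'$ have variance $O(\log\Lambda)$, and $\xi'$ has variance $O(\Lambda^2)$. A union bound and an integration by parts give
$$\|\xi'\|_\infty=O^*(\Lambda),\qquad|\langle v,\xi'v\rangle|\le O^*(1)\,\|v\|_2\|R^{-1/2}v\|_2.\tag{A.1}$$
It follows that $R^{1/2}\xi'R^{1/2}$ and $R^{-1/2}(H^\Lambda-i)^{-1}R^{-1/2}$ have norm $O^*(1)$. Since $\|R^{1/2}Q\|\le1/\Lambda$, we also have
$$(QH'Q-i)^{-1}=R^{1/2}Q\big(1+O^*(1/\Lambda)\big)QR^{1/2}.$$
The Schur complement of this block in $H'-i$ is thus $H^\Lambda-i+\mathcal E$, where
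$$\mathcal E=c'-c^\Lambda-P\xi'QR\xi'P+R^{-1/2}O^*(1/\Lambda)R^{-1/2}.$$

In the Fourier basis, the mean of $P\xi'QR\xi'P$ is diagonal, with entries
$$L^{-2}\sum_r\frac{\theta(\epsilon(r-p))^2}{1+|r|^2}=c'-c^\Lambda+O(|p|/\Lambda).$$
Here $r$ runs over the frequencies of $Q$. Each matrix entry has variance at most $CL^{-4}\sum_{|r|>\Lambda}|r|^{-4}\le CL^{-2}\Lambda^{-2}$. After multiplication by $R^{1/2}$ on both sides, the centered matrix therefore has mean square Hilbert–Schmidt norm $O^*(L^2\Lambda^{-2})$. Gaussian hypercontractivity gives $\|R^{1/2}\mathcal ER^{1/2}\|\le\Lambda^{-1/2}$.

The block inversion formula now yields
$$\|(H'-i)^{-1}P'-(H^\Lambda-i)^{-1}P\|\le\Lambda^{-1/3}.$$
Apply this along $\Lambda=2^kL^{400}$. The first choice of $H'$ shows that the resolvents of $H^\Lambda$ converge, with total displacement at most $L^{-100}$. The second choice identifies the limit as $(\mathcal H_L-i)^{-1}$. ∎

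## Appendix B. The free Green function

*Proof of Lemma 2.2.* On the plane, the kernel of $(-\Delta-w)^{-1}$ is the radial function $M^\infty(x)=\frac i4H_0^{(1)}(\sqrt w\,|x|)$, where $H_0^{(1)}$ is the Hankel function. It has a logarithmic singularity at the origin, and for $|x|\ge1$
$$|M^\infty(x)|^2\asymp|x|^{-1}e^{-2|x|\operatorname{Im}\sqrt w},\qquad\operatorname{Im}\sqrt w\asymp\gamma^2.\tag{B.1}$$
Periodization changes it by an amount that is exponentially small in $\gamma^2\sqrt{\mathcal V}\ge K^{A/2}$. By the Hausdorff–Young inequality, the frequency cutoff changes it by $O((\gamma\Lambda)^{-1/2})$ in $L^2\cap L^4$. Hence $M_w$ is within $L^{-100}$ of $M^\infty$ in $L^2\cap L^4$ on a fundamental domain. The same comparison in $L^2$ holds whenever $\operatorname{Im}w\ge\gamma^2$ and $|\operatorname{Re}w|\le2+4\operatorname{Im}w$, as used in Lemma 3.3(iii).

(i) We have $\operatorname{Im}m=\operatorname{Im}w\,\|M_w\|_2^2$ and $m'=\int M_w^2$. On the plane these quantities equal $\frac14-\frac{\arg w}{4\pi}$ and $-\frac1{4\pi w}$. The $L^4$ bound follows from (B.1). The dual lattice has spacing less than $\gamma^2$, so comparison with an integral gives
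$$\|M_w\|_\infty\le\frac1{\mathcal V}\sum_{|p|\le\gamma\Lambda}\frac1{||p|^2-w|}\le CK.$$

(ii) Feynman's parametrization shows that the Fourier transform of $(M^\infty)^2$ is
$$\frac1{4\pi}\int_0^1\frac{ds}{s(1-s)|q|^2-w}.$$
Its modulus is at most $C(\operatorname{Im}w)^{-1/2}\le C/\gamma$, uniformly in $q$.

(iii) Normalize $|M^\infty|^2$ to a probability density and pass to the variable $\gamma^2x$. By (B.1), the resulting radial density has bounded second moment and is bounded below on the annulus $1\le|x|\le2$. These two facts give the asserted bounds on the plane. The comparison error is negligible, because every nonzero frequency has $|q|\ge L^{-2}$. ∎
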